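\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{main}{Theorem 1}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\begin{document}
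\title{Effective base point freeness at log-terminal points in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a numerical criterion for an adjoint divisor $K_Y+B+M$ to be free at a log-terminal point $y$ of a pair of any dimension $n$. The volume $M^n$ has to exceed the normalized volume of the singularity. Only minimal log-canonical centers $Z$ have to be tested further, and degree $n^{\dim Z}\min\{1,\mld_y\}$ is enough for them. Thus Fujita's bound at $y$ tends to zero with the minimal log discrepancy, and a base point of $|K_Y+B+nL|$ is never a singular log-terminal point.
\end{abstract}
\maketitle

\subsection*{Contents}\

0. Introduction.

1. The invariants for singularities.

2. The main theorem.

3. A proof of the main theorem.

\subsection*{Notation}\

\begin{tabular}{ll}
klt, lc & Kawamata log-terminal, log-canonical\\
$A_\Theta(v)$ & the log discrepancy of a valuation $v$ for the boundary $\Theta$; $A=A_B$\\
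$\mld_y$ & the least log discrepancy for $(Y,B)$ of a divisor with center $y$\\
$\lct$ & the log-canonical threshold\\
$\lceil\cdot\rceil$, $\lfloor\cdot\rfloor$, $(\cdot)_+$ & round up, round down, positive part\\
$\sim_\Q$, $\sim_\R$, $\equiv$ & $\Q$-linear, $\R$-linear and numerical equivalence
\end{tabular}

\section{Introduction}

Let $Y$ be a normal projective variety over $\C$ of dimension $n\ge2$, and let $B$ be an effective $\Q$-divisor with $K_Y+B$ $\Q$-Cartier. Fix a closed point $y$ at which $(Y,B)$ is klt. Nothing more is assumed about the singularities away from $y$. Let $M$ be a nef and big $\Q$-Cartier $\Q$-divisor such that $K_Y+B+M$ is an integral divisor which is Cartier near $y$.

On surfaces, the numerical conditions on $M$ which keep $y$ out of the base locus of $|K_Y+B+M|$ are weaker at a singular point than at a smooth one ([ELM], [KM], [Kw]). The next theorem gives a criterion of this kind in every dimension.

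\begin{theorem}\label{main}
With the invariants defined below, suppose that $M^n>\delta$ and that $M^{\dim Z}\cdot Z\ge\delta'(Z)$ for every test center $Z$. Then $y\notin\Bs|K_Y+B+M|$.
\end{theorem}

\subsection*{Definition of $\delta$ and $\delta'$}
For a valuation $v$ with center $y$, put
\[
\vol(v)=\lim_{\lambda\to\infty}\frac{n!}{\lambda^n}\dim_\C\OO_{Y,y}/\{g\mid v(g)\ge\lambda\}.
\]

\begin{definition}
$\delta=\inf A(v)^n\vol(v)$, where $v$ runs over the quasi-monomial valuations with center $y$. This is the normalized volume of the singularity, introduced in [Li].
\end{definition}

A \emph{boundary} is a divisor $\Theta=B+D$ near $y$, where $D$ is a non-negative real combination of effective Cartier divisors and $(Y,\Theta)$ is lc at $y$. A subvariety $Z$ with $0<\dim Z<n$ is a \emph{test center} if it is the minimal lc center at $y$ of some boundary.

If $\mld_y\ge1$, let $f\colon V\to Y$ be the identity. Otherwise let $f$ extract one divisor computing $\mld_y$ (see 1.3). Write $K_V+\Theta_V=f^*(K_Y+\Theta)$. Suppose that the test center $Z$ is the minimal lc center of $\Theta$ at $y$. Let $Z'\subset V$ be its strict transform, and let $W$ be a prime divisor of $Z'$ with $y\in f(W)$. Put
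\[
c(\Theta_V,W)=\lct_W(V,\Theta_V;G)\cdot\ord_W(G|_{Z'}).
\]
Here the threshold is taken at the generic point of $W$, and $G$ is an effective $\Q$-Cartier divisor containing $W$ but not $Z'$. The number does not depend on $G$ (Lemma \ref{indep}). It plays the role of the log discrepancy of $W$ for the different on $Z$.

\begin{definition}
$\delta'(Z)=n^{\dim Z}\mu(Z)$, where $\mu(Z)=\sup_\Theta\inf_W c(\Theta_V,W)$ and $\Theta$ runs over the boundaries with minimal lc center $Z$ at $y$.
\end{definition}

The following bounds make Theorem \ref{main} explicit. Part (1) is known ([LX], [LLX]).

\begin{proposition}\label{bounds}\
\begin{enumerate}
\item $\delta\le n^n\min\{1,\mld_y\}$, and $\delta=n^n$ only if $y$ is a smooth point outside $\Supp B$.
\item $\delta'(Z)\le n^{\dim Z}\min\{1,\mld_y\}$ for every test center $Z$.
\end{enumerate}
\end{proposition}

\begin{remarks}
(1) The model for Theorem \ref{main} is Kawachi's criterion on surfaces [Kw], which continues [R], [EL] and [KM]. There the bound for curves is a log discrepancy at points of type $A$, is arbitrarily small at points of type $D$, and is absent at points of type $E$. In dimension three, criteria with constants adapted to terminal and some quotient singularities are due to Ein--Lazarsfeld--Ma\c sek [ELM] and Kakimi [Kk].

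(2) For smooth varieties of any dimension, effective bounds were obtained in [AS], [He] and [Ha], among others. Fujita's conjecture that $K_Y+(n+1)L$ is free for ample $L$ was proved recently in [O]. At a smooth point with $B=0$, Theorem \ref{main} contains the numerical form of that conjecture, which Kawamata proved for threefolds [Ka]. Our subject here is the dependence on the singularity.

(3) The proof builds on [O]. From there we take the minimization of an exponential average over bases and valuations, the use of the flag variety, and the comparison of a first variation with a Brunn--Minkowski estimate on the center. Two further ideas come from K-stability. One is to split a hyperplane section off a basis type divisor ([AZ], [LXZ]). The other is to add two valuations by the summation formula for multiplier ideals ([XZ]). What is added here is a first variation on the \emph{minimal} lc center, weighted by its different, together with the bound for that different by $\mld_y$. These produce $\delta'$.

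(4) The factor $n^{\dim Z}$ is sharp at smooth points, and the linear dependence on $\mld_y$ is sharp up to a factor $n$ (see 2.3). We do not claim that $\delta'$ is optimal for each singularity. We prove nothing about tangent vectors, so Fujita's very ampleness conjecture is not settled here.
\end{remarks}

Section 1 studies the invariants and proves Proposition \ref{bounds}. Section 2 gives corollaries and examples. Section 3 proves Theorem \ref{main}.

\section{The invariants for singularities}

\subsection{}
Centers of valuations are closed subvarieties. Let $\Val$ be the set of quasi-monomial valuations whose center on $Y$ contains $y$, including the trivial one. A pair is lc at $y$ if and only if its log discrepancy is non-negative on $\Val$.

Take a log resolution with simple normal crossing divisor $\sum E_j$. The monomial valuation with weights $u_j$ along a stratum has log discrepancy $\sum u_jA(E_j)$. Every $v$ has a \emph{retraction}, namely the monomial valuation with weights $v(E_j)$. Its center contains that of $v$. Its log discrepancy is at most that of $v$, with equality only if it equals $v$ ([JMu]).

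\subsection{}
Besides Kawamata--Viehweg vanishing, we use the following results.

\begin{itemize}
\item[(F1)] For an lc pair, an intersection of lc centers is a union of lc centers. Through each non-klt point there is a unique minimal lc center, and it is normal at that point. The pair has a dlt model, whose exceptional divisors all have coefficient one ([Fn, Theorems 9.1 and 10.4]).
\item[(F2)] Let $g\colon X\to V$ be such a dlt model and let $s\in V$ be a point, not necessarily closed. Any lc center of $X$ whose image contains $s$ contains an lc center whose image is the minimal lc center through $s$ ([Ko, Theorem 10]). For real coefficients, perturb the fractional part to a rational one.
\item[(F3)] Multiplier ideals on $(Y,B)$ satisfy
\[
\mathcal J\bigl((\mathfrak a_1+\dots+\mathfrak a_N)^c\bigr)=\sum_{c_i\ge0,\ \sum c_i=c}\mathcal J(\mathfrak a_1^{c_1}\cdots\mathfrak a_N^{c_N})
\]
([T], [JMi, Corollary 2]).
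\item[(F4)] Let $D_t$ be a fixed non-negative combination of families of effective Cartier divisors on $Y$, parametrized by a smooth variety. The set of $(z,t)$ such that $(Y,B)$ is klt and $(Y,B+D_t)$ is lc at $z$ is open. This follows from inversion of adjunction; see [Am].
\end{itemize}

\subsection{}
Suppose that $a=\mld_y<1$, and let $P$ be a divisor with center $y$ and $A(P)=a$. By [BCHM, Corollary 1.4.3] we can extract $P$. Passing to the relative ample model of $-P$, we get a projective birational morphism $f\colon V\to Y$ such that $V$ is normal, $-P$ is $\Q$-Cartier and $f$-ample, $f^{-1}(y)=P$ as sets, and $f$ is an isomorphism elsewhere. This is the morphism of the introduction. If $\mld_y\ge1$, we put $P=0$. In both cases the divisor $B_V$ defined by $K_V+B_V=f^*(K_Y+B)$ is effective.

Let $\Theta$, $Z$, $W$ be as in the definition of $c(\Theta_V,W)$. Then $Z'$ is an lc center of $(V,\Theta_V)$. The divisor $W$ is not, because $y\in f(W)\subsetneq Z$. By (F1), $Z'$ is the minimal lc center through the generic point of $W$, and it is normal there.

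\subsection{}
In this subsection $\Xi$ is an effective $\R$-divisor on $V$, and $W$ is a prime divisor of a subvariety $Z'\subsetneq V$. We work near the generic point of $W$. We assume that $(V,\Xi)$ is lc there, with minimal lc center $Z'$. For an effective $\Q$-Cartier divisor $G$ containing $W$ but not $Z'$, put
\[
c_G=\lct_W(V,\Xi;G)\cdot\ord_W(G|_{Z'}).
\]

\begin{lemma}\label{chart}
Let $v$ be a nontrivial quasi-monomial valuation with $A_\Xi(v)=0$ whose center contains $Z'$. There are a birational model $g\colon X\to V$, prime divisors $E_1,\dots,E_m,F$ on $X$, a component $S$ of $\bigcap E_j$, and a component $T$ of $S\cap F$, with the following properties.
\begin{enumerate}
\item At the generic point of $T$, $X$ is smooth and $\sum E_j+F$ has simple normal crossings. Any prime divisor through $T$ which is $g$-exceptional, or is the strict transform of a component of $\Xi+G$, is one of the $E_j$ or $F$.
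\item $g(S)=Z'$ and $g(T)=W$.
\item $v$ is monomial in the $E_j$, along a stratum containing $S$.
\item $A_\Xi(E_j)=0$ and $A_\Xi(F)=e\,c_G$, where $e$ is the ramification index of $S\to Z'$ along $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every lc center contains $Z'$, so none lies in $G$. Hence $t=\lct_W(V,\Xi;G)$ is positive. The pair $(V,\Xi+tG)$ has an lc center between $W$ and $\Supp G$. Intersecting it with $Z'$, we see from (F1) that $W$ is an lc center of this pair. Let $g\colon X\to V$ be a dlt model of it.

Since $v(G)=0$, the valuation $v$ has log discrepancy zero on this model. So it is monomial along an lc center $S_0$ of $X$. Applying (F2) at the generic points of $Z'$ and of $W$, we find lc centers $S_0\supset S_1\supset S_2$ with $g(S_1)=Z'$ and $g(S_2)=W$.

The dlt pair has simple normal crossings at the generic point of $S_2$. So $S_1$ and $S_2$ are joined by a chain of strata, each of codimension one in the preceding one. Each has image $Z'$ or $W$. Let $S\supset T$ be consecutive strata with different images. Let $E_1,\dots,E_m$ be the components of the reduced boundary through $S$, and let $F$ be the remaining one through $T$. No other boundary component contains the lc center $T$. This proves (1), (2) and (3).

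We have $\ord_{E_j}G=0$ because $g(E_j)\supset Z'$. Hence $A_\Xi(E_j)=0$, and $g^*G=(\ord_FG)F$ near the generic point of $T$. Restricting to $S$ gives $\ord_FG=e\ord_W(G|_{Z'})$. Finally $A_\Xi(F)=t\ord_FG=e\,c_G$.
\end{proof}

\begin{lemma}\label{indep}
The number $c(\Xi,W)=c_G$ does not depend on $G$, and it is at most $1$. Moreover, given finitely many $G$ as above, there is a valuation $u$ with center $W$ such that
\[
A_\Xi(u)=c(\Xi,W),\qquad u(G)=\ord_W(G|_{Z'})\quad\text{for each of them.}
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{chart} to one $G$ and to any lc place $v$. Let $u$ be the monomial valuation along $T$ with weight $1/e$ on $F$ and a large weight on each $E_j$. Then $A_\Xi(u)=c_G$. For any other $G'$, a local equation of a multiple of $G'$ does not vanish identically on $S$. So $u(G')=\ord_W(G'|_{Z'})$ once the weights are large enough. It follows that $c_{G'}\le c_G$, and equality holds by symmetry.

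Now take $G$ to be the Cartier divisor of a function which restricts to a uniformizer of $W$ on $Z'$. Then $c_G=\lct_W(V,\Xi;G)\le1$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Proposition \ref{bounds}]
(1) The inequality $\delta\le n^n$ and its equality case are in [LX]; see also [LLX]. Let a divisor with center $y$ have log discrepancy $a$. At a general point of it on a smooth model, take the monomial valuation with weight $1/a$ on the divisor and weight $1$ on the other coordinates. It has log discrepancy $n$ and volume at most $a$. So $\delta\le n^na$.

(2) Lemma \ref{indep} gives $\mu(Z)\le1$. Suppose that $a=\mld_y<1$, and let $\Theta$ be a boundary with minimal lc center $Z$. Since $P=f^{-1}(y)$ is $\Q$-Cartier, $P\cap Z'$ contains a prime divisor $W$ of $Z'$. Put $o=\ord_W(P|_{Z'})$ and $c=c(\Theta_V,W)$. We show that $c\le a$.

The coefficient of $P$ in $\Theta_V$ is at least $1-a$. Taking $G=P$, we get
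\[
c\le ao.
\]
On the other hand $\Xi=\Theta_V-(1-a)P$ is effective, and $Z'$ is still its minimal lc center at $W$. Let $G$ be Cartier with $\ord_W(G|_{Z'})=1$. Lemma \ref{indep} gives $u$ with $A_\Xi(u)\le1$, $u(G)=1$ and $u(P)=o$. Hence
\[
c\le A_{\Theta_V}(u)\le1-(1-a)o.
\]
Multiply the first inequality by $1-a$ and the second by $a$, and add. The result is $c\le a$.
\end{proof}

\section{The main theorem}

\subsection{}
We keep the assumptions of the introduction. In terms of $\mu$, the statement to be proved is the following.

\begin{main}
If $M^n>\delta$, and $M^d\cdot Z\ge n^d\mu(Z)$ for each test center $Z$ of each dimension $d$, then $y\notin\Bs|K_Y+B+M|$.
\end{main}

\subsection{}
Proposition \ref{bounds}(2) gives a version in which only two numbers attached to the singularity appear.

\begin{corollary}\label{cormld}
Suppose that $M^n>\delta$, and that $M^d\cdot Z\ge n^d\min\{1,\mld_y\}$ for every subvariety $Z$ through $y$ of dimension $d$, where $0<d<n$. Then $y\notin\Bs|K_Y+B+M|$.
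\end{corollary}

\begin{corollary}\label{corfujita}
Suppose that $M\equiv mL$, where $L$ is an ample Cartier divisor and $m$ is rational.
\begin{enumerate}
\item If $m>n\min\{1,\mld_y\}^{1/n}$, then $y\notin\Bs|K_Y+B+M|$. In particular $m=1$ suffices when $\mld_y<n^{-n}$.
\item If $m=n$ and $y\in\Bs|K_Y+B+M|$, then $Y$ is smooth at $y$, $y\notin\Supp B$, and $L^n=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $M^d\cdot Z\ge m^d$ for all $Z$ of dimension $d$. So in both cases the conditions of Corollary \ref{cormld} for $d<n$ hold. In (1) we also have $M^n>\delta$, by Proposition \ref{bounds}(1). In (2) we must have $n^nL^n\le\delta\le n^n$, and the equality case applies.
\end{proof}

For instance, let $Y$ have canonical singularities and let $K_Y$ be ample and Cartier. Then $|(n+1)K_Y|$ is free at every singular point of $Y$.

\subsection{}
Let $n=2$ and $B=0$, and let $y$ be a quotient singularity with local fundamental group of order $r$. Then $\delta=4/r$ ([LLX]). If a curve $C$ is a test center, then $(Y,C)$ is purely log-terminal at $y$. So the group is cyclic, the different is $1-1/r$, and $\delta'(C)=2/r$. At points of type $D$ or $E$ there is no test center. This is the division into types found in [Kw].

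The next example limits possible improvements. Let the group of $r$-th roots of unity act on $\PP(1,w,\dots,w,w+1)$ by multiplying the coordinates $x_1,\dots,x_n$ and fixing $x_0$. The action is free in codimension one. Let $Y$ be the quotient, $B=0$, and $y$ the image of $(1:0:\dots:0)$. Then $\mld_y=n/r$ and $\delta=n^n/r$.

Let $M$ be the sum of the images of the divisors $\{x_i=0\}$, $i\ge1$. Then $K_Y+M\sim-\{x_0=0\}$ has no sections. Nevertheless
\[
M^n=\frac{(nw+1)^n}{r\,w^{n-1}(w+1)}>\delta,\qquad
M^d\cdot Z\ge\frac1r\Bigl(\frac{nw+1}{w+1}\Bigr)^d
\]
for every $Z$ of dimension $d$. The last inequality is seen by degenerating the preimage of $Z$ to a sum of coordinate subspaces.

Let $w\to\infty$. The case $r=1$ shows that $n^d$ cannot be replaced by $(n-\varepsilon)^d$ in Corollary \ref{cormld}. The case $r>n$ shows that $n^d\mld_y$ cannot be replaced by $(n-\varepsilon)^d\mld_y/n$.

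\section{A proof of the main theorem}

Throughout this section $L=\frac{n+1}{n}M$. We construct boundaries $B+D$ with $D\sim_\R L$ which are not klt at $y$. We show that a part $\sigma L$ of $D$, with $\sigma>1/(n+1)$, can be chosen to miss $y$. If the minimal lc center is $y$, we remove that part and apply vanishing. If it has positive dimension, we get an upper bound for $\sigma$ which is a contradiction.

\subsection{}
We first fix some constants and reduce to the case of an ample $M$.

\begin{lemma}\label{reduction}
We may assume that $M$ is ample and that there are constants $C\ge1$, $0<\theta<1$, $\tau>0$, $0<\gamma\le1$ with the following properties, where $\kappa=\gamma/(2C(n+2))$.
\begin{enumerate}
\item $v(D)\le C\,A(v)$ for all $v\in\Val$ and all effective $D\sim_\Q L$.
\item Some $v_0\in\Val$ with center $y$ has $A(v_0)^n\vol(v_0)\le\theta^nM^n$.
\item $e^{\tau\theta n/(n+1)}\int_0^1n\lambda^{n-1}e^{-\tau\lambda}\,d\lambda<e^{-\gamma}$.
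\item $(1+\kappa)^dM^d\cdot Z\ge n^d\mu(Z)$ for each test center $Z$ of dimension $d$.
\end{enumerate}
Here (2) and (4) take the place of the hypotheses of Theorem \ref{main}, and $f$ is unchanged.
\end{lemma}

\begin{proof}
Let $g\colon X\to Y$ be a log resolution of $(Y,B)$. Since the pair is klt at $y$, we have $A\ge c_0A_X$ on $\Val$ for some $c_0>0$, where $A_X$ is the log discrepancy of $(X,0)$. Also $v(D)\le A_X(v)\mult_xg^*D$ for a point $x$ of the center of $v$ on $X$. These multiplicities are bounded by the degree of $g^*L$ in a projective embedding of $X$. So we can choose $C\ge1$ such that (1) holds with $C/2$ in place of $C$.

Since $M^n>\delta$, we can choose $v_0$ and $\theta$ such that (2) is strict. The left side of (3) equals $1$ at $\tau=0$, and its derivative there is $(\theta-1)n/(n+1)<0$. This gives $\tau$ and $\gamma$.

Write $M\sim_\Q M'+E$ with $M'$ ample and $E$ effective. For a small rational $\varepsilon>0$, replace $B$ and $M$ by $B+\varepsilon E$ and the ample divisor $M-\varepsilon E$. Their sum does not change. The new log discrepancy lies between $A/2$ and $A$ on $\Val$, so (1) and (2) hold. Every new boundary is an old one, so no test center is added and $\mu(Z)$ does not increase. Finally $(M-\varepsilon E)^d\cdot Z\ge(1-\varepsilon)^dM^d\cdot Z$, which gives (4).
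\end{proof}

\subsection{}
Choose a positive integer $r$ such that $H=rL$ is a very ample Cartier divisor. Put $R_k=H^0(Y,kH)$ and $N_k=\dim R_k$. Fix $s_0\in R_1$ with $s_0(y)\ne0$. We regard $s\in R_k$ as the function $s/s_0^k$, so that $R_0\subset R_1\subset\cdots$.

A basis of $R_k$ is \emph{adapted} to $v$ if each subspace $\{s\mid v(s)\ge\lambda\}$ is spanned by members of the basis. Following [O], put
\[
\Phi_k(v)=\frac{e^{A(v)}}{N_k}\min_{(s_i)}\sum_{i=1}^{N_k}e^{-v(s_i)/rk},
\qquad \varphi_k=\inf_{v\in\Val}\Phi_k(v).
\]
The minimum is over all bases of $R_k$, and it is attained by the adapted ones. Recall that any two filtrations of a finite-dimensional vector space have a common adapted basis.

\begin{lemma}\label{minimum}
There is $c_1>0$ such that $c_1\le\varphi_k\le e^{-\gamma}$ for all large $k$. For these $k$ the infimum is attained, and every minimizer $v$ has $A(v)\ge\gamma/C$.
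\end{lemma}

\begin{proof}
Scale $v_0$ so that $\vol(v_0)=L^n$. Then $A(v_0)\le\theta n/(n+1)$. For each $\lambda>0$, at most $(\lambda^n+o(1))N_k$ members of an adapted basis have $v_0(s_i)<\lambda rk$. Hence $\limsup\Phi_k(\tau v_0)$ is at most the left side of Lemma \ref{reduction}(3). So $\varphi_k\le e^{-\gamma}$ for large $k$.

Put $j=\lfloor k/2C\rfloor$. By Lemma \ref{reduction}(1), every nonzero $s\in R_j$ has $v(s)/rk\le A(v)/2$. Using a basis adapted to both $v$ and $R_j$, we obtain
\begin{equation}\label{coercive}
\Phi_k(v)\ge(N_j/N_k)e^{A(v)/2}\ge c_1e^{A(v)/2}.
\end{equation}
The same bound on $v$ gives $\Phi_k(v)\ge e^{-CA(v)}$. Thus a minimizer has $A(v)\ge\gamma/C$.

It remains to prove attainment. Fix a basis and a log resolution of $B+\sum\dv(s_i)$, with divisors $E_j$. Retraction preserves the $v(s_i)$ and does not increase $A$. So for this basis we are minimizing a continuous function on finitely many cones of weights, one for each stratum meeting the fiber over $y$. By \eqref{coercive}, the minimum exists. Its value depends only on the numbers $A(E_j)$ and $\ord_{E_j}(s_i)$, and on the list of these strata.

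The bases form an algebraic variety. By generic resolution and noetherian induction, the resolutions can be chosen so that only finitely many such data occur. One of them gives $\varphi_k$.
\end{proof}

\subsection{}
Let $k$ be large, put $q=rk$ and $N=N_k$, and let $v$ be a minimizer of $\Phi_k$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the values of $v$ on an adapted basis. We always order such a basis so that $v(s_i)=\lambda_i$.

For $0\le j\le k$, let $\Sigma_j$ be the sum of $e^{-v(s)/q}$ over a basis of $R_j$ adapted to $v$. Put $p_i=e^{-\lambda_i/q}/\Sigma_k$, so that $\sum p_i=1$. To an adapted basis $\mathbf s$ of $R_k$ we attach
\[
D_{\mathbf s}=\frac1q\sum_ip_i\dv(s_i)\sim_\R L,
\]
where $\dv(s_i)\in|kH|$ is the divisor of the section.

\begin{lemma}\label{lc}
For every adapted basis $\mathbf s$, the pair $(Y,B+D_{\mathbf s})$ is lc at $y$, and $A(v)=v(D_{\mathbf s})$.
\end{lemma}

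\begin{proof}
We claim that for every $u\in\Val$,
\begin{equation}\label{sum}
N\varphi_k\le e^{A(v)+A(u)}\sum_ie^{-(v(s_i)+u(s_i))/q}.
\end{equation}
Choose rational numbers $0\le a_i\le v(s_i)+u(s_i)$, not all zero. Choose a positive integer $m$ such that $m/a_i$ is an integer whenever $a_i>0$. Let $\mathfrak a\subsetneq\OO_{Y,y}$ be generated by the corresponding $s_i^{m/a_i}$, and put $c=m\lct_y(Y,B;\mathfrak a)$. A multiple $v'$ of a divisor computing this threshold satisfies $A(v')=c$ and $v'(s_i)\ge a_i$ for all $i$.

For $0<c'<c$ the ideal $\mathcal J(\mathfrak a^{c'/m})$ is trivial at $y$. The ring $\OO_{Y,y}$ is local, so one of the summands in (F3) is trivial. Thus there are $c_i\ge0$ with $\sum c_i=c'$ such that $B+\sum_{a_i>0}(c_i/a_i)\dv(s_i)$ is klt at $y$. Evaluating $v$ and $u$ on it and adding, we get $A(v)+A(u)\ge c'$.

Hence $A(v')\le A(v)+A(u)$. Now use $\varphi_k\le\Phi_k(v')$ and let $a_i$ tend to $v(s_i)+u(s_i)$. This proves \eqref{sum}.

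Replace $u$ by $\varepsilon u$ in \eqref{sum}. Equality holds at $\varepsilon=0$, so differentiation gives $A(u)\ge u(D_{\mathbf s})$. Finally, $\Phi_k(tv)$ has its minimum at $t=1$, which gives $A(v)=v(D_{\mathbf s})$.
\end{proof}

We also need this at points near $y$. Call a complete flag $U_1\subset\dots\subset U_N=R_k$ \emph{adapted} if $U_i=\langle s_1,\dots,s_i\rangle$ for an adapted basis. Let $\mathfrak b(U_i)$ be the base ideal of $U_i$.

\begin{lemma}\label{near}
There is a neighborhood $Y^\circ$ of $y$ such that
\[
\frac1q\sum_ip_i\,u(\mathfrak b(U_i))\le A(u)
\]
for every adapted flag and every quasi-monomial valuation $u$ whose center meets $Y^\circ$.
\end{lemma}

\begin{proof}
The adapted flags form a product $\mathcal B$ of flag varieties. Locally on $\mathcal B$ we can choose an algebraic family of bases $\mathbf s$ giving the flags, and $u(\mathfrak b(U_i))\le u(s_i)$. By Lemma \ref{lc} and (F4), the inequality holds for all pairs (point of the center, flag) in an open neighborhood of $\{y\}\times\mathcal B$. Since $\mathcal B$ is proper, this neighborhood contains some $Y^\circ\times\mathcal B$.
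\end{proof}

\subsection{}
From now on $k$ tends to infinity along a sequence on which $\varphi_k$ tends to $\liminf_j\varphi_j$. This limit is positive by Lemma \ref{minimum}. Put
\[
\sigma=\frac1k\sum_{j=0}^{k-1}\frac{\Sigma_j}{\Sigma_k}.
\]

\begin{lemma}\label{sigma}
$\displaystyle\liminf\sigma\ge\frac{1+2\kappa}{n+1}$.
\end{lemma}

\begin{proof}
For $1\le j\le k$ we have
\[
\Sigma_j=N_je^{-jA(v)/k}\,\Phi_j\bigl(\tfrac jk\,v\bigr)\ge N_je^{-jA(v)/k}\varphi_j,
\]
with equality for $j=k$. Since $A(v)\ge\gamma/C$,
\[
\frac{\Sigma_j}{\Sigma_k}\ge\frac{N_j\varphi_j}{N_k\varphi_k}\Bigl(1+\bigl(1-\tfrac jk\bigr)\frac\gamma C\Bigr).
\]
By the choice of the sequence, $\varphi_j/\varphi_k\ge1-o(1)$ as $j,k\to\infty$. Therefore
\[
\liminf\sigma\ge\int_0^1x^n\Bigl(1+(1-x)\frac\gamma C\Bigr)dx=\frac1{n+1}\Bigl(1+\frac\gamma{C(n+2)}\Bigr).\qedhere
\]
\end{proof}

\subsection{}
Let $\mathfrak c_i$ be the base ideal of $\{s\in R_k\mid v(s)\ge\lambda_i\}$. For $u\in\Val$ put
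\[
A^\circ(u)=A(u)-\frac1q\sum_ip_i\,u(\mathfrak c_i).
\]
By Lemma \ref{lc}, every adapted basis satisfies
\begin{equation}\label{any}
0\le A_{B+D_{\mathbf s}}(u)\le A^\circ(u).
\end{equation}
Choose each $s_i$ general in $\{s\mid v(s)\ge\lambda_i\}$. This gives an adapted basis. Let $\Theta=B+D_{\mathbf s}$ be its boundary. Then
\begin{equation}\label{general}
A_\Theta(u)\ge(1-1/q)A^\circ(u).
\end{equation}
Indeed, take a log resolution of $B$ and the $\mathfrak c_i$. By Bertini's theorem, the moving parts $D_i'$ of the $\dv(s_i)$ are reduced, share no components, and form a simple normal crossing divisor together with the divisors of the resolution. Hence $u(\sum D_i')\le A^\circ(u)$. On the other hand $A^\circ(u)-A_\Theta(u)=\frac1q\sum p_iu(D_i')$.

Since $v$ is nontrivial and $A_\Theta(v)=0$, the center of $v$ is an lc center of $\Theta$ through $y$. Let $Z$ be the minimal lc center of $\Theta$ at $y$, and put $d=\dim Z$. The center of $v$ contains $Z$. There are two cases.

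\medskip
\noindent\emph{Case 1: $d=0$.}
\smallskip

There is a divisorial valuation $u$ with center $y$ and $A_\Theta(u)=0$. By \eqref{general} and \eqref{any}, it is an lc place of $B+D_{\mathbf s}$ for \emph{every} adapted basis.

Take $\mathbf s$ adapted both to $v$ and to the filtration $R_0\subset\dots\subset R_k$. A member of $R_{k-l}$, seen as a section of $kH$, is divisible by $s_0^l$. The members of $\mathbf s$ in $R_{k-l}$ have total weight $\sum p_i=\Sigma_{k-l}/\Sigma_k$. Summing over $l=1,\dots,k$, we find that
\[
D=D_{\mathbf s}-\frac\sigma r\dv(s_0)
\]
is effective. It agrees with $D_{\mathbf s}$ near $y$, and $D\sim_\R(1-\sigma)\frac{n+1}nM$. For large $k$, Lemma \ref{sigma} shows that $M-D$ is ample.

Let $H'$ be a general member of $|H|$ through $y$. Put $\Theta'=B+(1-\varepsilon)D+\varepsilon'H'$, where $0<\varepsilon\ll\varepsilon'\ll1$. Then $(Y,\Theta')$ is klt on a punctured neighborhood of $y$, and $A_{\Theta'}(u)<0$. Moreover $Q=B+M-\Theta'$ is ample.

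On a log resolution $g\colon X\to Y$, Kawamata--Viehweg vanishing gives $H^1(Y,\mathcal F)=0$ for
\[
\mathcal F=g_*\OO_X(K_X+\lceil g^*Q\rceil)\subset\OO_Y(K_Y+B+M).
\]
Near $y$, this subsheaf is defined by the multiplier ideal of $(Y,\Theta')$. So $y$ is an isolated point of the support of the quotient. The global sections of $K_Y+B+M$ surject onto those of the quotient, and hence one of them does not vanish at $y$. This is the assertion of Theorem \ref{main}.

\medskip
\noindent\emph{Case 2: $d>0$.}
\smallskip

We show that this case does not occur for large $k$. The subvariety $Z$ varies with $k$, so all constants in $O(\cdot)$ below are chosen independent of $k$ and $Z$. Put
\[
\rho=\frac{r(n+1)}{1+\kappa},\qquad b=\min\Bigl\{1,\frac{H^d\cdot Z}{\rho^d}\Bigr\}.
\]
Then $\rho^{-n}\le b\le1$. Since $Z$ is a test center, Lemmas \ref{indep} and \ref{reduction}(4) give $\mu(Z)\le b$. So there is a prime divisor $W\subset Z'$ with $y\in f(W)$ and $c(\Theta_V,W)\le(1+1/k)b$.

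The center of $v$ on $V$ contains $Z'$. Apply Lemma \ref{chart} to $\Xi=\Theta_V$ and $v$. The centers on $Y$ of the resulting divisors $E_j$ and $F$ contain $y$. By \eqref{general},
\begin{equation}\label{disc}
A^\circ(E_j)=0,\qquad A^\circ(F)\le eb\,(1+O(1/k)).
\end{equation}

Let $\xi$ be a general point of $T$. Its image in $Y$ lies in $Y^\circ\cap\{s_0\ne0\}$, because $y\in f(W)$. Its image $\zeta\in W$ is a smooth point of $Z'$. There are analytic coordinates
\[
x_1,\dots,x_m,\quad t_1,\dots,t_d,\quad z_1,\dots,z_{n-m-d}
\]
at $\xi$ such that $E_j=\{x_j=0\}$, $F=\{t_1=0\}$, and the map $S\to Z'$ is given by $(t_1^e,t_2,\dots,t_d)$. They can be taken algebraic except for a unit factor in $t_1$, which does not affect monomial valuations.

For an exponent $\beta=(\beta_x,\beta_t,\beta_z)$ put
\[
\ell(\beta)=\frac{\beta_{t_1}}{eb}+\beta_{t_2}+\dots+\beta_{t_d}.
\]
Order the monomials first by their value under $v$, then lexicographically in $\beta_x$, then by $\ell$, and finally lexicographically in the remaining exponents. This is a well-ordering compatible with multiplication. Let $\nu(s)\in\Z_{\ge0}^n$ be the least exponent in the expansion of $s$ at $\xi$, and put $\Gamma_j=\nu(R_j\setminus\{0\})$. Then
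\[
\#\Gamma_j=N_j,\qquad\Gamma_j\subset\Gamma_{j+1},\qquad\Gamma_i+\Gamma_j\subset\Gamma_{i+j}.
\]
Sections representing the elements of $\Gamma_j$ form a basis of $R_j$ adapted to $v$. From now on $s_1,\dots,s_N$ is such a basis of $R_k$, with $\nu(s_1)>\dots>\nu(s_N)$.

\begin{claim}\label{moment}
Put $\ell_i=\ell(\nu(s_i))-\ord_F(\mathfrak c_i)/eb$. Then $\sum_ip_i\ell_i\le dq+O(1)$.
\end{claim}

\begin{proof}
Take $1\gg\varepsilon_1\gg\dots\gg\varepsilon_m\gg\varepsilon>0$ and put $u_j=v(x_j)+\varepsilon_j$. Let $u$ be the monomial valuation which gives the exponent $\beta$ the value $\sum u_j\beta_{x_j}+\varepsilon\ell(\beta)$. Each $s_i$ has only finitely many coordinatewise minimal exponents. So $u(s_i)$ is the value of $\nu(s_i)$, and $u(s_1)\ge\dots\ge u(s_N)$. Hence $u(\mathfrak b(U_i))=u(s_i)$ for the associated flag.

We have $0\le B_V\le\Theta_V$. By Lemma \ref{chart}(1), the crepant pull back of $B$ is therefore supported on $\sum E_j+F$ near $\xi$. So Lemma \ref{near} reads
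\[
\frac1q\sum_ip_i\Bigl(\sum_ju_j\,\nu(s_i)_{x_j}+\varepsilon\,\ell(\nu(s_i))\Bigr)
\le\sum_ju_jA(E_j)+\varepsilon\Bigl(\frac{A(F)}{eb}+d-1\Bigr).
\]
Since $\nu(s_i)_{x_j}\ge\ord_{E_j}(\mathfrak c_i)$ and $A^\circ(E_j)=0$, we have $\frac1q\sum_ip_i\nu(s_i)_{x_j}\ge A(E_j)$. We may thus drop the terms with $u_j$ on both sides. What remains is
\[
\frac1q\sum_ip_i\ell_i\le\frac{A^\circ(F)}{eb}+d-1,
\]
and the claim follows from \eqref{disc}.
\end{proof}

Let $\Lambda\cong\Z^d$ be the sublattice of $\Z^n$ with basis the exponents of $t_1^e,t_2,\dots,t_d$. For a coset $\alpha\in\Z^n/\Lambda$, put $n_\alpha(j)=\#(\Gamma_j\cap\alpha)$. We consider only cosets with $n_\alpha(k)>0$. The value of $v$ is constant on each coset; call it $v(\alpha)$. Then
\begin{equation}\label{cosets}
\Sigma_j=\sum_\alpha e^{-v(\alpha)/q}n_\alpha(j)\qquad(0\le j\le k).
\end{equation}
Define
\[
P_\alpha=\frac{e^{-v(\alpha)/q}n_\alpha(k)}{\Sigma_k},\qquad
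w_\alpha=\Bigl(\frac{d!\,n_\alpha(k)}b\Bigr)^{1/d}.
\]
Note that $\sum P_\alpha=1$.

\begin{claim}\label{upper}
$\sum_\alpha P_\alpha w_\alpha\le(d+1)q+O(1)$.
\end{claim}

\begin{proof}
The indices $i$ with $\nu(s_i)\in\alpha$ have the same $p_i$ and the same $\mathfrak c_i$. They give distinct points
\[
\Bigl(\Bigl\lfloor\frac{\nu(s_i)_{t_1}-\ord_F(\mathfrak c_i)}e\Bigr\rfloor,\ \nu(s_i)_{t_2},\dots,\nu(s_i)_{t_d}\Bigr)\in\Z_{\ge0}^d.
\]
At the $i$-th point, the linear form $\psi(a)=a_1/b+a_2+\dots+a_d$ is at most $\ell_i$.

Attach to each point the unit cube having it as lowest corner. The union lies in $\R_{\ge0}^d$ and has volume $n_\alpha(k)$. This is also the volume of the simplex $\{\psi\le w_\alpha\}$ in $\R_{\ge0}^d$. So the mean of $\psi$ on the union is at least its mean on the simplex, which is $dw_\alpha/(d+1)$. On each cube, $\psi$ exceeds its value at the corner by at most $d/b\le n\rho^n$.

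Hence the mean of the $\ell_i$ over the coset is at least $dw_\alpha/(d+1)-n\rho^n$. Multiply by $P_\alpha$, sum over $\alpha$, and use Claim \ref{moment}.
\end{proof}

\begin{claim}\label{growth}
There is an integer $l_0$, independent of $k$ and $Z$, such that for $l_0<l\le k$,
\[
n_\alpha(k-l)\le n_\alpha(k)\Bigl(1-\frac{\rho\,(l-l_0)}{w_\alpha}\Bigr)_+^d.
\]
\end{claim}

\begin{proof}
If $s$ does not vanish identically on $Z$, then $s|_S$ is a nonzero series in $t_1^e,t_2,\dots,t_d$. So $\nu(s)$ lies in $\Lambda$ and depends only on $s|_Z$. Consequently $\#(\Gamma_l\cap\Lambda)\ge\dim(R_l|_Z)$.

First we bound this dimension. The integer $h=\lceil b\rho^d\rceil$ is at most $H^d\cdot Z$ and at most $\lceil\rho^n\rceil$. General $g_0,\dots,g_d\in R_1$ define a finite map $Z\to\PP^d$ of degree $H^d\cdot Z$. For a general $g\in R_1$, the function $g/g_0$ generates the field extension. So the products of $g^i$, for $0\le i<h$, with the monomials of degree $l-i$ in $g_0,\dots,g_d$ are independent on $Z$. Thus
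\begin{equation}\label{hilbert}
\#(\Gamma_l\cap\Lambda)\ge b\rho^d(l-h)^d/d!\qquad(l\ge h).
\end{equation}

Next we find a unit cube. Choose $l_1$ and $a$ such that $l_1f^*H-aP$ is very ample on $V$, with $a\ge0$, and put $l_2=\lceil\rho^n\rceil$. The sections of $l_2(l_1f^*H-aP)$ lie in $R_{l_1l_2}$ and generate the $l_2$-jets of $Z'$ at $\zeta$. Hence there are $g_0',\dots,g_d'\in R_{l_1l_2}$ whose ratios $g_i'/g_0'$ on $Z'$ agree with the coordinates $t_1^e,t_2,\dots,t_d$ up to terms of order greater than $l_2$.

Those terms have $\ell>l_2$, while the coordinates have $\ell\le1/b\le l_2$. So the differences $\nu(g_i')-\nu(g_0')$ are the basis vectors of $\Lambda$. Taking products, we see that $\Gamma_{l_3}\cap\Lambda$ contains a translate of $\{0,1\}^d$, where $l_3=nl_1l_2$.

For nonempty finite sets $I,J\subset\Z^d$, the Brunn--Minkowski inequality for $I+[0,1]^d$ and $J+[0,1]^d$ says that
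\[
\#\bigl(I+J+\{0,1\}^d\bigr)^{1/d}\ge(\#I)^{1/d}+(\#J)^{1/d}.
\]
Put $l_0=l_2+l_3$. We may assume that $n_\alpha(k-l)>0$. Take for $I$ a translate of $\Gamma_{k-l}\cap\alpha$, and take $J=\Gamma_{l-l_3}\cap\Lambda$. A translate of $I+J+\{0,1\}^d$ lies in $\Gamma_k\cap\alpha$. With \eqref{hilbert} we get
\[
w_\alpha\ge\Bigl(\frac{d!\,n_\alpha(k-l)}b\Bigr)^{1/d}+\rho\,(l-l_0),
\]
which is the claim.
\end{proof}

We can now finish the proof. For $l\le l_0$ we use $n_\alpha(k-l)\le n_\alpha(k)$. For $l>l_0$ we use Claim \ref{growth} and compare the sum with an integral. This gives
\[
\sum_{l=1}^kn_\alpha(k-l)\le n_\alpha(k)\Bigl(l_0+\frac{w_\alpha}{(d+1)\rho}\Bigr).
\]
By \eqref{cosets} and Claim \ref{upper},
\[
k\sigma\le l_0+\frac{\sum_\alpha P_\alpha w_\alpha}{(d+1)\rho}\le\frac q\rho+O(1).
\]
In other words,
\[
\sigma\le\frac{1+\kappa}{n+1}+O(1/k).
\]
For large $k$ this contradicts Lemma \ref{sigma}. So Case 1 holds for all large $k$ in our sequence, and Theorem \ref{main} is proved. \qed

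\end{document}
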